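\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Chow}{\operatorname{Chow}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\one}{\mathbf{1}}

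\title{Divided powers and the Chow scheme over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classical Chow variety is constructed from a projective embedding, and in positive characteristic it depends on that embedding. Using divided powers, we define families of effective cycles intrinsically over any noetherian scheme. For a projective scheme, we prove that the resulting functor is represented by a disjoint union of projective schemes.
\end{abstract}
\maketitle

\section*{Introduction}

It is an old problem to define families of effective cycles over arbitrary, possibly non-reduced, base schemes in such a way that the resulting functor is intrinsic and representable. This was done in characteristic zero by Ang\'eniol \cite{Ang}, and for zero-cycles by Rydh \cite{Ryd08}. We solve the problem for cycles of any dimension on a projective scheme over any noetherian base. A family of $d$-cycles will be a rule that attaches a multiplicative element of the dual of a divided power to every suitable subscheme cut out by $d$ equations, see Definition~\ref{def:family}. This gives a functor $\Chow_d(X/S)$ that involves no embedding of $X$. An embedding splits it into parts $\Chow_{d,r}(X/S)$ according to the degree $r$.

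\begin{thmx}\label{thm:A}
Let $S$ be a noetherian scheme, let $X\subseteq\PP^N_S$ be a closed subscheme, and let $d,r\ge1$.
\begin{enumerate}[(i)]
\item The functor $\Chow_{d,r}(X/S)$ on noetherian $S$-schemes is represented by a projective $S$-scheme.
\item Its points over an algebraically closed field $k$ are the effective $d$-cycles of degree $r$ on $X_k$.
\item For each $m\ge1$, the Chow form with respect to the $m$th Veronese embedding defines a finite and universally injective morphism from $\Chow_{d,r}(X/S)$ to a projective space over $S$. It is a closed immersion if $m\ge Nr$, or if $r!$ is invertible on $S$.
\end{enumerate}
\end{thmx}

The second result shows that the infinitesimal structure is the expected one in the cases where cycles should be the same thing as subschemes.

\begin{thmx}\label{thm:B}
There is a canonical morphism $\Hilb_{\le d}(X/S)\to\Chow_d(X/S)$, taking a subscheme of dimension at most $d$ to its $d$-cycle. It is an open immersion on the locus of smooth subschemes of pure dimension $d$. If $X$ is smooth over $S$ of pure relative dimension $d+1$, then it identifies the scheme of relative effective Cartier divisors with $\Chow_d(X/S)$.
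\end{thmx}

\par\vspace{\baselineskip}
\noindent\textbf{Background.} Chow and van der Waerden \cite{CW} showed that the Chow forms of the cycles of given dimension and degree make up a closed subset of a projective space. With its reduced structure this is the Chow variety. Nagata \cite{Nag} found that in positive characteristic it can change with the embedding. Functorial descriptions over seminormal bases, and descriptions up to universal homeomorphism, are given in \cite[I.3--I.4]{Kol96} and \cite{SV}. These do not see nilpotents in the base. This is a real obstacle in moduli theory, and for divisors it was circumvented by Koll\'ar \cite{Kol19} with a notion that lies between the Hilbert scheme and the Chow variety.

The idea of describing a family of cycles by the families of zero-cycles obtained from local projections is due to Barlet \cite{Bar}, who worked over reduced complex spaces. Ang\'eniol \cite{Ang} extended this to non-reduced bases by means of fundamental classes. His method recovers norms from traces and is confined to characteristic zero. The closest earlier work is Rydh's thesis \cite{Ryd08}. Building on Roby \cite{Rob63,Rob80} and Deligne \cite{Del}, it shows that zero-cycles are parametrized in every characteristic by the scheme of divided powers. It also proposes a functor in higher dimension, defined through projections, whose representability is left open in general. Our definition is modelled on those of Barlet and Rydh, with slices in place of projections. We do not claim that it agrees with the functors of \cite{Ang} or \cite{Ryd08} on all non-reduced bases. Over a field, Theorem~\ref{thm:A} shows that the underlying reduced scheme is the classical Chow variety, for every embedding in characteristic zero and for every sufficiently high Veronese embedding in general.

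Our method has a parallel in S\ae d\'en St\aa hl's description of the Rees algebra of a module \cite{St}. There, an object defined by all maps to free modules is found intrinsically in the dual of the algebra of divided powers, and is computed in a polynomial ring by a single versal map. Here, the Chow forms of all Veronese embeddings are read off from elements of duals of divided powers, and the main point is that a single Veronese embedding determines all the others.

\par\vspace{\baselineskip}
\noindent\textbf{Structure of the article.} Section~\ref{sec:zero} recalls families of zero-cycles, and shows that those of bounded multiplicity are determined by forms of bounded degree. In Section~\ref{sec:fam} we define families of cycles and show how to construct them from their intersections with hypersurfaces. Section~\ref{sec:res} translates these data into infinite collections of polynomials, called resultants. In Section~\ref{sec:rep} we show that finitely many of the polynomials suffice, which gives Theorem~\ref{thm:A}. Theorem~\ref{thm:B} is proved in Section~\ref{sec:hilb}.

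\section{Divided powers and families of zero-cycles}\label{sec:zero}

We write $E_m$ for the free $\Z$-module of forms of degree $m$ in $z_0,\dots,z_N$. A polynomial is \emph{primitive} if its coefficients generate the unit ideal. If $P\to T$ is smooth, then an open subset of $P$ is \emph{fibrewise dense}, respectively \emph{large}, if its complement has codimension at least $1$, respectively $2$, in every fibre. We will use the following known facts repeatedly.

\begin{lemma}\label{lem:ext}
Let $P\to T$ be a smooth morphism of noetherian schemes and let $U\subseteq P$ be open.
\begin{enumerate}[(i)]
\item If $U$ is fibrewise dense, then it is schematically dense.
\item If $U$ is large, then $\cO(P)=\cO(U)$. In particular, two relative Cartier divisors that agree on $U$ are equal.
\item If $P\setminus U$ has codimension at least $3$ in every fibre, then every relative effective Cartier divisor on $U$ extends to one on $P$.
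\end{enumerate}
\end{lemma}

See \cite[11.10.10 and 19.9.8]{EGA} and \cite[Corollary~22]{Kol19}. When we argue \emph{by density} we are referring to (i). We also need the following form of it. For a module $M$ over any ring $A$, an element of $M[t_1,\dots,t_s]$ that vanishes on a fibrewise dense open subset of $\A^s_A$ is zero. Indeed, we may take $A$ local, and a primitive polynomial is a non-zero-divisor on $M[t_1,\dots,t_s]$ by McCoy's theorem.

Let $B$ be an $A$-algebra. The dual of the module of divided powers $\Gamma^n(B)$ is the module of homogeneous polynomial laws $B\to A$ of degree $n$, see \cite{Rob63}. For a free module $E$ of finite rank we have
\begin{equation}\label{eq:dual}
\Gamma^n(E)^\ast=\Sym^n(E^\ast)
\end{equation}
by \cite[Theorem~3.9]{St}. Concretely, the value of a law on $t_1b_1+\dots+t_sb_s$ is a polynomial in the $t_j$. Its coefficients are the values of the corresponding linear form on the elements $\gamma^{\nu_1}(b_1)\times\dots\times\gamma^{\nu_s}(b_s)$, and such elements span $\Gamma^n(B)$. The module $\Gamma^n(B)$ is an $A$-algebra with $\gamma^n(b)\gamma^n(c)=\gamma^n(bc)$. The algebra homomorphisms $\Gamma^n(B)\to A$ correspond to the unital multiplicative laws \cite{Rob80}, which we call \emph{norms}. An example is the determinant on a $B$-module that is locally free of rank $n$ over $A$.

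For a quasi-projective morphism $V\to T$, the spectra of these algebras glue to a separated $T$-scheme $\Gamma(V/T)=\coprod_n\Gamma^n(V/T)$, compatibly with base change. A section $\alpha$ of $\Gamma^n(V/T)$ is a \emph{family of zero-cycles} of degree $n$ on $V$, and we denote its norm by $\Nm_\alpha$. The following properties are established in \cite[Paper~I]{Ryd08}; see also \cite[6.3]{Del}.
\begin{enumerate}[(Z1)]
\item Over an algebraically closed field, the families are the effective zero-cycles $\sum[y_j]$, with norm $g\mapsto\prod g(y_j)$.
\item The support of a family is closed in $V$, and it is finite and universally open over $T$. The functor $\Gamma(-/T)$ preserves open and closed immersions. A family lies on an open subscheme if and only if its support does. It lies on a closed subscheme if and only if its norm factors through the corresponding quotient ring.
\item Families are added by multiplying norms. If the support of $\alpha$ is a disjoint union of closed subsets $W_j$, then $\alpha$ is uniquely a sum of families with supports $W_j$, called its \emph{parts}.
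\item We have $\Gamma^n(\PP^N_\Z/\Z)=(\PP^N_\Z)^n/\mathfrak{S}_n$, and $\Gamma^n(\Z[z_1,\dots,z_N])$ is the ring of multisymmetric polynomials.
\end{enumerate}
The ring in (Z4) is generated in total degree at most $\max(n,N(n-1))$ by \cite{Fle}. After inverting $n!$, it is generated by the elementary multisymmetric polynomials, see \cite{Ryd07}.

Locally on $T$, a line bundle on $V$ is trivial near the support of $\alpha$. Hence a section $\sigma$ of it has a norm $\Nm_\alpha(\sigma)$, which is a section of a line bundle on $T$. It is invertible exactly where $\sigma$ has no zero on the support. Applied to the universal form of degree $m$, this gives a primitive element of $\Sym^n(E_m^\ast)\otimes\cO_T$, defined locally and up to a unit. We thus get a morphism $c_m$ from $\Gamma^n(\PP^N_S/S)$ to the projective space of such elements.

\begin{lemma}\label{lem:norms}
Let $A$ be any ring, and let $V\subseteq\PP^N_A$ be defined by forms $G_1,\dots,G_s$. Let $P_m\in\Sym^n(E_m^\ast)\otimes A$, for $m\ge1$, be polynomials such that $P_1$ is primitive and, identically,
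\[P_{a+b}(gh)=P_a(g)P_b(h),\qquad P_m\Bigl(g+\sum h_jG_j\Bigr)=P_m(g).\]
Then there is a unique family $\alpha$ of degree $n$ on $V$ such that $\Nm_\alpha(g/\ell^m)=P_m(g)/P_1(\ell)^m$, after any base change and for any linear form $\ell$ with $P_1(\ell)$ invertible.
\end{lemma}
\begin{proof}
Such an $\ell$ exists after a faithfully flat extension of $A$, and the formula then defines a norm on the coordinate ring of $V\cap\{\ell\ne0\}$. The families given by $\ell$ and $\ell'$ both lie on $\{\ell\ell'\ne0\}$, and both norms send $g/(\ell\ell')^m$ to $P_{2m}(g)/P_2(\ell\ell')^m$. So the family is independent of $\ell$, and it descends to $A$.
\end{proof}

Let $\Gamma^n_{\le r}\subseteq\Gamma^n(\PP^N_S/S)$ be the set of cycles in which every geometric point has multiplicity at most $r$. It is open by (Z4). The important feature of the next result is that the bound on $m$ does not depend on $n$.

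\begin{proposition}\label{prop:versal}
Suppose that $m\ge Nr$, or that $r!$ is invertible on $S$. Then the restriction of $c_m$ to $\Gamma^n_{\le r}$ is an immersion for every $n$.
\end{proposition}
\begin{proof}
The morphism $c_m$ is proper and injective on geometric points. It is therefore enough to show that it is unramified on $\Gamma^n_{\le r}$. Let $k$ be an algebraically closed field over $S$. Let $\alpha,\alpha'$ be families over $k[\varepsilon]/\varepsilon^2$ with $c_m(\alpha)=c_m(\alpha')$ and with common reduction $\sum n_j[y_j]$, where the $y_j$ are distinct and $n_j\le r$. Choose coordinates with $z_0(y_j)\neq0$ for all $j$, and identify $E_m$ with the polynomials of degree at most $m$ in $z_1,\dots,z_N$. Since norms take $1$ to $1$, we have $\Nm_\alpha=\Nm_{\alpha'}$ on $E_m$.

On $E_m$, the parts $\alpha_j$ and $\alpha_j'$ at $y_j$ have norms $g(y_j)^{n_j}+\varepsilon\theta_j(g)$ and $g(y_j)^{n_j}+\varepsilon\theta_j'(g)$. Here $\theta_j$ and $\theta_j'$ are homogeneous of degree $n_j$ and vanish at $g=1$. Multiplying out gives
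\[\sum_j\frac{\theta_j(g)-\theta_j'(g)}{g(y_j)^{n_j}}=0.\]
The linear forms $g\mapsto g(y_j)$ are pairwise non-proportional, so no term has a pole. Each term is thus constant, and it is zero as we see by putting $g=1$. By \eqref{eq:dual}, the ring homomorphisms $\Gamma^{n_j}(k[z_1,\dots,z_N])\to k[\varepsilon]/\varepsilon^2$ given by $\alpha_j$ and $\alpha_j'$ agree on the image of $\Gamma^{n_j}(E_m)$. This image contains the elementary multisymmetric polynomials, and it spans a space containing all those of total degree at most $m$. It therefore generates the algebra, and $\alpha_j=\alpha_j'$.
\end{proof}

\section{Slices and families of cycles}\label{sec:fam}

Let $X$ be projective over the noetherian scheme $S$, and let $T$ be a noetherian $S$-scheme. All test schemes $T'$ and $T''$ below are noetherian.

\begin{definition}\label{def:system}
Let $Z\subseteq X_T$ be a closed subset whose non-empty fibres have pure dimension $d$. A \emph{slice} of $Z$ over a $T$-scheme $T'$ is a locally closed subscheme $V\subseteq X_{T'}$, defined near each of its points by $d$ equations, such that $V\cap Z_{T'}$ is finite over $T'$. A \emph{system} $\alpha$ with support $Z$ assigns to each slice $V$ a family of zero-cycles $\alpha(V)$ on $V$ with support $V\cap Z_{T'}$, subject to two conditions.
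\begin{enumerate}[(S1)]
\item The assignment commutes with base change in $T'$.
\item If a slice $V'$ is open in $V$, then $\alpha(V')$ is the part of $\alpha(V)$ on $V'\cap Z_{T'}$.
\end{enumerate}
\end{definition}

From now on we drop base changes from the notation when they are clear.

\begin{definition}\label{def:family}
A point $p\in X(T')$ is \emph{incident} to a system $\alpha$ if $\Nm_{\alpha(V)}(g)=0$ for every $T''\to T'$, every slice $V$ over $T''$ containing $p$, and every $g\in\cO(V)$ with $g(p)=0$. A \emph{carrier} of $\alpha$ is a closed subscheme $Y\subseteq X_T$ such that every $\alpha(V)$ lies on $Y$ and every $T'$-point of $Y$ is incident to $\alpha$. A \emph{family of $d$-cycles} is a system that has a carrier. The set of families over $T$ is denoted by $\Chow_d(X/S)(T)$.
\end{definition}

The condition on the points of $Y$ says that functions on $V\cap Y$ satisfy their characteristic polynomials. It is a scheme-theoretic version of one of the conditions on Chow forms in \cite{CW}.

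\begin{example}
If $d=0$, then the slices are open subsets, and a system is the same thing as the family of zero-cycles $\alpha(X_T)$. It has a carrier by the Cayley--Hamilton theorem for norms \cite[Lemma~1.21]{Che}. Hence $\Chow_0(X/S)=\Gamma(X/S)$. \hfill$\blacktriangle$
\end{example}

In what follows $d\ge1$, the scheme $S$ is affine, and $X\subseteq\PP^N_S$ is defined by forms $G_1,\dots,G_s$. For a tuple $e=(e_1,\dots,e_d)$ of positive integers, let $\A_e$ be the affine space over $T$ of tuples $f=(f_1,\dots,f_d)$ of forms of these degrees. Let $V(f)\subseteq X$ be the zero scheme of $f$. An \emph{elementary change} of a tuple adds to one entry a homogeneous combination of the other entries and the $G_j$. For a closed subset $Z\subseteq X_T$, let $U_e(Z)\subseteq\A_e$ be the open set where $V(f)\cap Z$ is finite.

\begin{lemma}\label{lem:codim}
Let $Z$ be a closed subset of dimension at most $d$ in a projective space over a field, and let $j\le d$. The tuples of forms of given positive degrees with $\dim Z\cap V(f_1,\dots,f_j)>d-j$ form a set of codimension at least $d-j+2$. In particular, $U_e(Z)$ is large whenever $Z\subseteq X_T$ has fibres of dimension at most $d$.
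\end{lemma}
\begin{proof}
Let $i\le j$ be the first index at which the dimension is too big. Then $f_i$ vanishes on a component of dimension $d-i+1$ of $Z\cap V(f_1,\dots,f_{i-1})$. This imposes at least $d-i+2$ linear conditions on $f_i$.
\end{proof}

For a system $\alpha$ and a $T'$-point $f$ of $U_e(Z)$, we write $\alpha(f)=\alpha(V(f))$. Then
\begin{equation}\label{eq:add}
\alpha(gh,f_2,\dots,f_d)=\alpha(g,f_2,\dots,f_d)+\alpha(h,f_2,\dots,f_d),
\end{equation}
and similarly in the other entries. Indeed, this follows from (S2) where $g,h,f_2,\dots,f_d$ have no common zero on $Z$, and then in the universal case by density. The fibres of $U_e(Z)$ are irreducible, so $\alpha(f)$ has degree $re_1\cdots e_d$ for a locally constant function $r$ on $T$. We call $r$ the \emph{degree} of $\alpha$.

\begin{lemma}\label{lem:support}
Let $Z$ be as in Definition~\ref{def:system}, let $P\to\A_e$ be \'etale, and let $W$ be an open subset of $(V(f)\cap Z)_P$ that is finite over $P$. If a family of zero-cycles on $X_P$ has support $W$ over a fibrewise dense open subset of $P$, then it has support $W$.
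\end{lemma}
\begin{proof}
We may assume that $T$ is the spectrum of a field. The universal $V(f)\cap Z$ is a vector bundle over $Z$, of pure dimension $\dim\A_e$. Thus every component of $W$ dominates a component of $P$. The same is true of the support by (Z2).
\end{proof}

\begin{proposition}\label{prop:extend}
Let $Z\subseteq Z'\subseteq X_T$ be closed subsets, where $Z$ is as in Definition~\ref{def:system} and $Z'$ has fibres of dimension at most $d$. Suppose that for every $e$ we are given a family of zero-cycles $\alpha(f)$ on the universal $V(f)$ over $U_e(Z')$, with support $V(f)\cap Z$. Suppose that these satisfy \eqref{eq:add} in each entry and are invariant under elementary changes. Then they come from a unique system with support $Z$.
\end{proposition}
\begin{proof}
By a \emph{pair} over $T'$ we mean a tuple $f\in\A_e(T')$ together with an open subset $W\subseteq V(f)\cap Z$ that is finite over $T'$. We first define a family $\alpha(f,W)$ for every pair.

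Suppose that $T'$ is \'etale over $\A_e$. Over the preimage of $U_e(Z')$, which is large, we take the part of $\alpha(f)$ on $W$. Locally on $T'$ there is a form $h$ without zeros on $W$. Our part is then a morphism to $\Gamma(V(f)\cap\{h\ne0\}/T')$, which is a disjoint union of affine $T'$-schemes. By Lemma~\ref{lem:ext}(ii) it extends uniquely to $T'$. The extension has support $W$ by Lemma~\ref{lem:support}.

An arbitrary pair is, \'etale locally on $T'$, pulled back from one of this kind. Indeed, isolated points in a fibre of $V(f)\cap Z\to\A_e$ spread out to an open and finite piece over an \'etale neighbourhood \cite[18.12.1]{EGA}, and two such pieces that agree in one fibre agree nearby. Two such presentations are refined by the open subset of their fibre product over $\A_e$ where the pieces agree. Hence \'etale descent defines $\alpha(f,W)$ in general. It commutes with base change and is additive in $W$. Moreover, as a family on $X$, it is unchanged by
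\begin{enumerate}[(a)]
\item multiplying an entry of $f$ by a form without zeros on $W$,
\item an elementary change of $f$.
\end{enumerate}
To see this, we reduce as above to the case where $T'$ is \'etale over the affine space of all the forms involved. There the assertions follow from the hypotheses by density.

Next we show that $\alpha(f,W)=\alpha(f',W)$ if $V(f)=V(f')$ near $W$. We may assume that $T'$ is strictly henselian and that $W$ is local, with closed point $y$. Let $\cO$ be the local ring of $\PP^N_{T'}$ at $y$, and let $I\subseteq\cO$ be the ideal of $X$. Consider a tuple $\varphi\in\cO^d$ that generates the ideal of $V(f)$ modulo $I$. Write $\varphi_i=g_i/h_i$ with forms of positive degree and $h_i(y)\ne0$. By (a), the family $\alpha(g,W)$ depends only on $\varphi$, and is unchanged when an entry of $\varphi$ is multiplied by a unit. By (a) and (b), it is unchanged when we apply an elementary matrix to $\varphi$ or add an element of $I^d$. Two $d$-tuples generating the same ideal of a local ring differ by an invertible matrix, and this is a product of elementary and diagonal matrices. The claim follows.

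Finally, let $V$ be a slice. \'Etale locally on $T'$, the set $V\cap Z$ is a disjoint union of open and closed pieces $W_j$, near each of which $V$ is defined by a tuple of forms $f^{(j)}$. The sum $\sum_j\alpha(f^{(j)},W_j)$ is independent of all choices, so it descends to a family $\alpha(V)$. Conditions (S1) and (S2) hold by construction. Every step was forced by these conditions, which proves uniqueness.
\end{proof}

By density, a system is therefore determined by the $\alpha(f)$ for $f$ in any fibrewise dense open subsets of the $\A_e$.

Let $\cF$ be a coherent sheaf on $X_T$, flat over $T$, whose support $Z'$ has fibres of dimension at most $d$. The union $Z$ of the $d$-dimensional components of the fibres is closed. Let $Z^\circ\subseteq Z$ be the set of points where the fibre of $\cF$ is Cohen--Macaulay. It is open in $Z'$ by \cite[12.1.1]{EGA}, and $Z'\setminus Z^\circ$ has fibres of dimension less than $d$. If a slice $V$ meets $Z'$ inside $Z^\circ$, then its local equations are regular sequences on the fibres of $\cF$. So $\cF|_V$ is finite and locally free over the base.

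\begin{proposition}\label{prop:sheaf}
There is a unique system $[\cF]$ with support $Z$ whose norm on $V$ is the determinant on $\cF|_V$ whenever $V\cap Z'\subseteq Z^\circ$. It commutes with base change.
\end{proposition}
\begin{proof}
The determinant defines $\alpha(f)$ on the fibrewise dense open set $U^\circ\subseteq U_e(Z')$ where $V(f)\cap Z'\subseteq Z^\circ$. Its degree $n$ is locally constant on $T$. We will extend it to a small affine open subset $U\subseteq U_e(Z')$, over which some form $h$ has no zeros on $V(f)\cap Z'$.

Let $B$ be the coordinate ring of $X_U\cap\{h\ne0\}$, and let $K$ be the Koszul complex of $f$ on $\cF$ over this affine scheme. It is a bounded complex of flat $\cO(U)$-modules with finitely generated cohomology, so it is perfect. Take $b_1=1,b_2,\dots,b_q\in B$ and put $b=\sum t_jb_j$. Let $\Omega\subseteq U\times\A^q$ be the open set where $b$ has no zeros on $V(f)\cap Z'$. Over $\Omega$, multiplication by $b$ is a quasi-isomorphism of $K$, and so it has a determinant \cite{KM}. Over $U^\circ$ this agrees with $\Nm_{\alpha(f)}(b)$. The union of $\Omega$ and $(U\cap U^\circ)\times\A^q$ is large, so $\Nm_{\alpha(f)}(b)\in\cO(U)[t_1,\dots,t_q]$. Hence the homomorphism $\Gamma^n(B)\to\cO(U\cap U^\circ)$ takes values in $\cO(U)$.

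The extension has support $V(f)\cap Z$ by Lemma~\ref{lem:support}. By density, it lies on $V(f)$, satisfies \eqref{eq:add}, and is invariant under elementary changes. Proposition~\ref{prop:extend} now gives a system. For pairs with $W$ lying in $Z^\circ$, density also shows that $\alpha(f,W)$ is given by the determinant. Uniqueness is clear, and it implies compatibility with base change.
\end{proof}

\section{Resultants}\label{sec:res}

We now use tuples $(f_0,\dots,f_d)$ of $d+1$ forms, and write $\one=(1,\dots,1)$. The axioms below are familiar properties of the classical resultant, see \cite{Jou}.

\begin{definition}
Let $A$ be any ring over $S$. A \emph{resultant} of degree $r$ over $A$ is a collection of polynomials $\Res_e(f_0,\dots,f_d)$ over $A$ in the coefficients of forms of degrees $e=(e_0,\dots,e_d)$, one for each tuple $e$ of positive integers, such that:
\begin{enumerate}[(R1)]
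\item $\Res_e$ is homogeneous of degree $r\prod_{j\ne i}e_j$ in $f_i$, and $\Res_\one$ is primitive;
\item $\Res$ is multiplicative in each entry;
\item $\Res$ is invariant under elementary changes.
\end{enumerate}
\end{definition}

A unit $u$ rescales a resultant by $\Res_e\mapsto u^{e_0\cdots e_d}\Res_e$. The resultants in which a given coefficient of $\Res_\one$ is $1$ are represented by an affine $S$-scheme, a priori not of finite type. These glue by rescaling to a scheme $C$, with an affine morphism
\[C\to\mathbf{P}\]
to the projective space over $S$ of polynomials of the same multidegree as $\Res_\one$.

By (R2) every $\Res_e$ is primitive. It therefore defines a relative Cartier divisor $D_e$ on the product $\PP_e$ of the projective spaces of forms of degrees $e_0,\dots,e_d$. These divisors determine the point of $C$. Indeed, if $\Res'_e=u_e\Res_e$ for all $e$, then $u_e=u_\one^{e_0\cdots e_d}$ by (R2).

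Let $\alpha$ be a system with support $Z$. Let $U^i\subseteq\PP_e$ be the open set where the entries other than $f_i$ define a slice. The norm of $f_i$ on this slice defines a relative effective Cartier divisor $D^i$ on $U^i$. The next lemma is an analogue of Weil reciprocity.

\begin{lemma}\label{lem:recip}
We have $D^i=D^j$ on $U^i\cap U^j$.
\end{lemma}
\begin{proof}
We may take $(i,j)=(0,1)$ and test on a tuple over an artinian local ring $A$ with algebraically closed residue field $k$. The closed fibre $Z_1$ of $Z\cap V(f_2,\dots,f_d)$ has dimension at most one. Let $\langle g,h\rangle\subseteq A$ be the ideal generated by the norm of $h$ with respect to $\alpha(g,f_2,\dots,f_d)$. It is multiplicative in both arguments, and it is the unit ideal if $g$ and $h$ have no common zero on $Z_1$. We must show that $\langle f_0,f_1\rangle=\langle f_1,f_0\rangle$.

Multiplying $f_0$ and $f_1$ by general forms changes neither side. We may thus assume that they have the same degree $a$ and are linearly independent on each curve in $Z_1$. Then $V=V(\lambda f_0+\mu f_1,f_2,\dots,f_d)$ is a slice over $\PP^1_A$. On $V$ we have the section
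\[\sigma=f_0/\mu=-f_1/\lambda\]
of $\cO(a)\boxtimes\cO(-1)$. Its norm is a section of a line bundle $L$ on $\PP^1_A$, and its values at $(1:0)$ and $(0:1)$ generate our two ideals.

The degree of $L$ on $\PP^1_k$ is constant as $(f_0,f_1)$ runs through the irreducible $k$-variety of pairs satisfying the independence condition. A general pair has no common zero on $Z_1$, and then the norm of $\sigma$ trivializes $L$. So the degree is zero. Hence $L$ is trivial on $\PP^1_A$, and the norm of $\sigma$ is constant.
\end{proof}

\begin{proposition}\label{prop:tores}
A system of degree $r$ over $T$ determines a unique morphism $T\to C$ such that $D_e$ restricts to $D^i$ on $U^i$ for all $e$ and $i$.
\end{proposition}
\begin{proof}
Outside $U^0\cup U^1$, either $Z\cap V(f_2,\dots,f_d)$ has dimension greater than one, or each of $f_0$ and $f_1$ vanishes on one of its curves. By Lemma~\ref{lem:codim} this has codimension at least $3$ in each fibre. By Lemmas~\ref{lem:recip} and~\ref{lem:ext}(iii), the $D^i$ glue and extend to a relative effective Cartier divisor $D_e$ on $\PP_e$. It has the multidegree required in (R1).

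By uniqueness we may work \'etale locally on $T$. So we can choose linear forms $x_0,\dots,x_d$ with no common zero on $Z$. Let $\Res_e$ be the equation of $D_e$ with $\Res_e(x_0^{e_0},\dots,x_d^{e_d})=1$. We check the axioms in the entry $f_0$, the other entries being similar. Write $f=(f_1,\dots,f_d)$.

The polynomials $\Res(gh,f)$ and $\Res(g,f)\Res(h,f)$ define the same divisor on the large open set where $f$ defines a slice. They thus differ by a unit on $T$, which is $1$ by the normalization. This gives (R2). If $\ell$ is a linear form without zeros on $V(f)\cap Z$, then
\begin{equation}\label{eq:poisson}
\Res(g,f)=\Res(\ell,f)^{e_0}\cdot\Nm_{\alpha(f)}(g/\ell^{e_0}).
\end{equation}
Indeed, as polynomials in $g$ the two sides define the same divisor, and they agree at $g=\ell^{e_0}$. Since $\alpha(f)$ lies on $V(f)$, we get (R3) by density.
\end{proof}

\begin{example}\label{ex:cycle}
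Let $\sum m_i[Z_i]$ be an effective $d$-cycle of degree $r$ over an algebraically closed field, and let $\alpha=[\bigoplus\cO_{Z_i}^{\oplus m_i}]$. For general $f$ the schemes $Z_i\cap V(f)$ are reduced and disjoint by Bertini's theorem, and $\alpha(f)=\sum m_i[Z_i\cap V(f)]$. Thus all multiplicities of $\alpha(f)$ are at most $r$, however large the degrees of the $f_j$ are. It also follows that $\Res_{(m,\dots,m)}$ is the Chow form of the cycle in the $m$th Veronese embedding. \hfill$\blacktriangle$
\end{example}

\begin{proposition}\label{prop:field}
Over an algebraically closed field $k$, Example~\ref{ex:cycle} gives a bijection from the effective $d$-cycles of degree $r$ on $X_k$ to $C(k)$. In particular, $C\to\mathbf{P}$ is universally injective.
\end{proposition}
\begin{proof}
A cycle is determined by its Chow form, so we need only prove surjectivity. Let $\Res$ be a resultant over $k$. Call $f=(f_1,\dots,f_d)$ \emph{admissible} if $\Res(-,f)$ is non-zero on linear forms. Lemma~\ref{lem:norms} then gives a zero-cycle $\alpha(f)$ on $V(f)$, varying algebraically with $f$, such that $\Res(g,f)=0$ if and only if $g$ vanishes at a point of $\alpha(f)$. Let $\Lambda_y$ denote the space of linear forms vanishing at $y$.

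Let $(\ell_1,\dots,\ell_d)$ be an admissible tuple of linear forms. \emph{We claim that if $y$ is a point of $\alpha(\ell_1,\dots,\ell_d)$, then for general $h\in\Lambda_y$ the tuple $(h,\ell_2,\dots,\ell_d)$ is admissible and its zero-cycle contains $y$.}

Put $R(g,h)=\Res(g,h,\ell_2,\dots,\ell_d)$. Let $\alpha(h)$ and $\beta(g)$ be the zero-cycles given by $R(-,h)$ and $R(g,-)$, when these are non-zero on linear forms. For any point $y$, the cycle $\beta(g)$ is defined for general $g\in\Lambda_y$. Otherwise $y$ would be a point of $\alpha(h)$, and hence a zero of $h$, for a general linear form $h$. In the same way $\alpha(h)$ is defined for general $h\in\Lambda_y$. It is thus enough to show that $\alpha(\ell_1)$ is supported in the closed set
\[Q=\{y: R\text{ vanishes on }\Lambda_y\times\Lambda_y\}.\]

For a point $y$, consider the set of pairs $(g,y')$ with $g\in\Lambda_y$ and $y'$ a point of $\beta(g)$. Take its finitely many components that dominate $\Lambda_y$, and let $Q_{y,j}$ be the closures of their images in $\PP^N$. If some $Q_{y,j}$ is a single point, then every $g\in\Lambda_y$ vanishes there. So that point is $y$, and $y\in Q$.

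Now let $h$ have degree $N$, and let $y$ be a point of $\alpha(h)$. Then $R(g,h)=0$ for all $g\in\Lambda_y$, so $h$ vanishes on some $Q_{y,j}$. If $y\notin Q$, then $Q_{y,j}$ has positive dimension, and this imposes at least $N+1$ conditions on $h$. As $y$ depends on at most $N$ parameters, $\alpha(h)$ is supported in $Q$ for general $h$. By continuity this holds whenever $\alpha(h)$ is defined. Taking $h=\ell_1^N$ proves the claim.

Let $Z$ be the closed set of $y\in X$ such that $\Res_\one$ vanishes on $\Lambda_y^{d+1}$. Applying the claim to each entry in turn shows that $\alpha(\ell_1,\dots,\ell_d)$ is supported in $Z$. Its support is then all of $Z\cap V(\ell_1,\dots,\ell_d)$, by the definition of $Z$. So $\dim Z\le d$.

By (R3), the polynomial $\Res_\one$ is invariant under $\mathrm{SL}_{d+1}$, and hence so is each of its irreducible factors. Every factor therefore involves $\ell_0$. At a general zero of the factor, the tuple $(\ell_1,\dots,\ell_d)$ is then general, and so $\ell_0,\dots,\ell_d$ have a common zero on a $d$-dimensional component of $Z$. The factor is thus the Chow form of such a component. After rescaling we get $\Res_\one=\Res'_\one$, where $\Res'$ is the resultant of a cycle.

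Finally, suppose that $\Res_{(1,e')}=\Res'_{(1,e')}$. A zero-cycle over $k$ is determined by the norms of linear forms, so the two resultants give the same $\alpha(f)$ for general $f$ of degrees $e'$. By Lemma~\ref{lem:norms} we get $\Res_{(e_0,e')}=\Res'_{(e_0,e')}$ for all $e_0$. Repeating this in each entry gives $\Res=\Res'$.
\end{proof}

Given a morphism $T\to C$, consider for each $e$ the vector bundle on $X_T$ whose fibre at $p$ consists of the tuples vanishing at $p$. The coefficients of the restrictions of all the $\Res_e$ to these bundles define a closed subscheme
\[Y_{\Res}\subseteq X_T,\]
whose formation commutes with base change. A point $p\in X(T')$ lies in $Y_{\Res}$ if and only if $\Res$ vanishes on all tuples vanishing at $p$, after any base change.

\begin{proposition}\label{prop:equiv}
For noetherian $T$, Proposition~\ref{prop:tores} gives a bijection from the systems of degree $r$ over $T$ to $C(T)$.
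\end{proposition}
\begin{proof}
Given $T\to C$, let $Z$ be the underlying set of $Y_{\Res}$. By Proposition~\ref{prop:field}, its geometric fibres are the supports of the corresponding cycles. Moreover, $\Res(-,f)$ is primitive on linear forms wherever $V(f)\cap Z$ is finite. Lemma~\ref{lem:norms} gives families $\alpha(f)$ on $V(f)$. Their supports are $V(f)\cap Z$, as can be checked at geometric points. By (R2), (R3) and Proposition~\ref{prop:extend}, they come from a unique system.

The divisors of this system agree with the given $D_e$ on the large open set $U^0$, and hence everywhere. Conversely, a system is recovered from its resultant by \eqref{eq:poisson} and the uniqueness in Proposition~\ref{prop:extend}.
\end{proof}

\section{Representability of the Chow functor}\label{sec:rep}

The scheme $C$ was defined using infinitely many coordinates. We now use Proposition~\ref{prop:versal} to show that finitely many of them generate the rest.

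\begin{theorem}\label{thm:finite}
The morphism $C\to\mathbf{P}$ is finite.
\end{theorem}
\begin{proof}
We first show that it is integral. Let $\cO$ be a valuation ring over $S$ with algebraically closed fraction field $K$. By Proposition~\ref{prop:field}, a $K$-point of $C$ comes from a quotient of $\cO_{X_K}^{\oplus r}$, that is, from a $K$-point of a projective Quot scheme over $S$. This Quot scheme maps to $C$ by Propositions~\ref{prop:sheaf} and~\ref{prop:tores}, so the point extends to $\cO$. Hence $C$ is universally closed over $S$, and therefore over $\mathbf{P}$. An affine and universally closed morphism is integral \cite[Tag~01WM]{Stacks}.

Let $\Spec A\subseteq C$ be the preimage of a standard affine chart of $\mathbf{P}$, and put $m=Nr$. Let $A'\subseteq A$ be the $\cO(S)$-subalgebra generated by the coefficients of the $\Res_e$ with $e\in\{1,m\}^{d+1}$. It is enough to show that $A'=A$. By integrality and Proposition~\ref{prop:field}, the morphism $\Spec A\to\Spec A'$ is a universal homeomorphism.

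We show that $\Res_e$ has coefficients in $A'$ by induction on the number of entries of $e$ outside $\{1,m\}$. The axioms treat all entries alike, so we may assume that $e=(e_0,e')$ and that the assertion holds for $(1,e')$ and $(m,e')$. Let $f=(f_1,\dots,f_d)$ be the tuple of degrees $e'$ with indeterminate coefficients $t$. Where $\Res(-,f)$ is primitive on linear forms, Lemma~\ref{lem:norms} gives a family of zero-cycles of degree $n=re_1\cdots e_d$. Let $\Omega\subseteq\Spec A[t]$ be the open subset where, in addition, all multiplicities are at most $r$. It is fibrewise dense by Example~\ref{ex:cycle} and Proposition~\ref{prop:field}, and we have a morphism $\alpha\colon\Omega\to\Gamma^n_{\le r}$.

The set $\Omega$ is the preimage of a fibrewise dense open subset $\Omega'\subseteq\Spec A'[t]$. The map $\pi\colon\Omega\to\Omega'$ is surjective, and $\cO_{\Omega'}\to\pi_\ast\cO_\Omega$ is injective. The composition $c_m\circ\alpha$ is given by $\Res_{(m,e')}(-,f)$, so it equals $\psi\circ\pi$ for a morphism $\psi$ on $\Omega'$. By Proposition~\ref{prop:versal}, $c_m$ identifies $\Gamma^n_{\le r}$ with a locally closed subscheme of the target. The two properties of $\pi$ imply that $\psi$ factors through this subscheme. Hence $\alpha$ is pulled back from a family $\alpha'$ over $\Omega'$.

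Now let $\ell$ and $g$ be forms of degrees $1$ and $e_0$ with indeterminate coefficients. Where $f$ is in $\Omega$ and $\Res(\ell,f)$ is invertible, we have
\[\Res_e(g,f)=\Res_{(1,e')}(\ell,f)^{e_0}\cdot\Nm_{\alpha'}(g/\ell^{e_0}),\]
and the right-hand side is defined over $A'$. Thus $\Res_e$, viewed as a polynomial with coefficients in the $A'$-module $A/A'$, vanishes on a fibrewise dense open set. It is therefore zero, as required.
\end{proof}

It remains to single out the systems that have a carrier.

\begin{lemma}\label{lem:carrier}
Let $\alpha$ be a system over $T$ with resultant $\Res$. The points incident to $\alpha$ are precisely the points of $Y_{\Res}$. Locally on $T$, let $H_1,\dots,H_q$ be forms defining $Y_{\Res}$. Then $\alpha$ has a carrier if and only if, identically in forms of all degrees,
\begin{equation}\label{eq:closed}
\Res\Bigl(f_0+\sum h_jH_j,f_1,\dots,f_d\Bigr)=\Res(f_0,f_1,\dots,f_d).
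\end{equation}
In that case $Y_{\Res}$ is a carrier.
\end{lemma}
\begin{proof}
Let $p\in X(T')$, and let $P\to T'$ be the vector bundle of tuples $(f_0,\dots,f_d)$ of given degrees vanishing at $p$. On a fibrewise dense open subset $P^\circ$, the tuple $f=(f_1,\dots,f_d)$ defines a slice, and $f_0$ has no zero on $V(f)\cap Z$ other than $p$. On $P^\circ$, the resultant generates the same ideal as the norm of $f_0$. If $p$ is incident, then the resultant vanishes on $P$ by density, so $p$ lies in $Y_{\Res}$.

Conversely, let $p$ lie in $Y_{\Res}$, let $V$ be a slice containing $p$, and let $g(p)=0$. We may assume that the base is strictly henselian, and replace $\alpha(V)$ by its part on the connected component $W$ of $V\cap Z$ containing $p$. Near $W$ we can write $V=V(f)$ and $g=f_0/h$ with $h$ invertible. The tuple $(f_0,f)$ and the set $W$ are pulled back from a scheme \'etale over $P$. Over $P^\circ$, the norm of $f_0$ on the part at $W$ is a unit times the resultant, and so it is zero. By density it is zero everywhere. Thus $p$ is incident.

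It follows that $\alpha$ has a carrier if and only if every $\alpha(V)$ lies on $Y_{\Res}$. By density and the construction in Proposition~\ref{prop:extend}, it is enough that this holds for the $\alpha(f)$. By \eqref{eq:poisson} and (Z2), this is equivalent to \eqref{eq:closed}.
\end{proof}

\begin{lemma}\label{lem:sheafcarrier}
In the situation of Proposition~\ref{prop:sheaf}, the ideal of $Y_{\Res}$ annihilates $\cF$ on $X^\circ=X_T\setminus(Z'\setminus Z^\circ)$, and $[\cF]$ is a family of cycles.
\end{lemma}
\begin{proof}
Let $P\to X^\circ$ be the vector bundle of tuples of given degrees vanishing at the tautological point. On an open subset of $P$, fibrewise dense over $X^\circ$, the set $V(f_1,\dots,f_d)\cap Z'$ is finite and contained in $Z^\circ$. There the resultant is a unit times the determinant of $f_0$ on $\cF/(f_1,\dots,f_d)\cF$. So it annihilates $\cF/(f_0,\dots,f_d)\cF$. It therefore annihilates the restriction of this sheaf to the tautological point, which is the pull-back of $\cF$ to $P$. By the module form of density, all its coefficients annihilate $\cF|_{X^\circ}$.

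Consequently $[\cF](f)$ lies on $Y_{\Res}$ whenever $V(f)\cap Z'\subseteq Z^\circ$. Now \eqref{eq:closed} follows by density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Systems glue over open covers of the base. So do families, since Lemma~\ref{lem:carrier} provides a canonical carrier. We may therefore assume that $S$ is affine.

By Proposition~\ref{prop:equiv} and Theorem~\ref{thm:finite}, the systems of degree $r$ are represented by the projective scheme $C$. The formation of $Y_{\Res}$ commutes with base change. Hence the coefficients of the identities \eqref{eq:closed} define a closed subscheme of $C$ that represents $\Chow_{d,r}(X/S)$. This proves (i). Part (ii) follows from Proposition~\ref{prop:field} and Lemma~\ref{lem:sheafcarrier}.

The morphism in (iii) is given by $\Res_{(m,\dots,m)}$. It is proper and injective on geometric points, so it is finite and universally injective. Under the hypotheses of Proposition~\ref{prop:versal}, we show that it is a monomorphism, and hence a closed immersion. Let $\alpha$ and $\alpha'$ be systems with the same divisor $D_{(m,\dots,m)}$. They have the same cycles at geometric points, and thus the same support $Z$. Suppose that they have the same $D_{(m,e')}$. By Proposition~\ref{prop:versal}, we have $\alpha(f)=\alpha'(f)$ where the multiplicities are at most $r$, and so on all of $U_{e'}(Z)$ by density. Then they have the same $D_{(e_0,e')}$ for every $e_0$. Repeating this in each entry shows that all the $D_e$ agree, so $\alpha=\alpha'$.
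\end{proof}

\begin{remark}
The rule $(\alpha+\beta)(V)=\alpha(V)+\beta(V)$ makes $\Chow_d(X/S)$ a commutative monoid scheme. The sum has a carrier because resultants multiply, so that $Y_{\Res}$ can only grow. Similarly, a finite morphism $\varphi\colon X\to X'$ induces a push-forward by $(\varphi_\ast\alpha)(V)=\varphi_\ast\alpha(\varphi^{-1}V)$, since $\varphi$ takes incident points to incident points.
\end{remark}

\section{Comparison with the Hilbert scheme}\label{sec:hilb}

By Lemma~\ref{lem:sheafcarrier}, the rule $Y\mapsto[\cO_Y]$ defines a morphism $\Hilb_{\le d}(X/S)\to\Chow_d(X/S)$. It does not depend on the embedding, because the description of $[\cF]$ in Proposition~\ref{prop:sheaf} does not. The next two propositions complete the proof of Theorem~\ref{thm:B}.

\begin{proposition}
This morphism is an open immersion on the locus of smooth subschemes of pure dimension $d$.
\end{proposition}
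\begin{proof}
It is injective on geometric points of this locus, so we need to show that it is \'etale. Let $A$ be an artinian local ring over $S$ with algebraically closed residue field $k$. Let $\alpha$ be a family over $A$ whose reduction is $[\cO_Z]$, with $Z\subseteq X_k$ smooth. It suffices to show that $\alpha=[\cO_Y]$ for a unique flat lifting $Y$ of $Z$. We take $Y=Y_{\Res}$.

Let $y\in Z$ be a closed point. Choose functions $x_1,\dots,x_d$ on $X_A$ near $y$ that restrict to local coordinates on $Z$ at $y$, and put $R=A[[u_1,\dots,u_d]]$. A suitable open neighbourhood $V$ of $y$ in the subscheme $\{x=u\}$ of $X_R$ is a slice with $V\cap Y=\Spec\widehat{\cO}_{Y,y}$. The family $\alpha(V)$ has degree one, as we see over the closed point. Its norm is therefore an $R$-algebra homomorphism $\Nm\colon\widehat{\cO}_{Y,y}\to R$.

The tautological point of $V\cap Y$ is incident to $\alpha$. Applying this to $g\otimes1-1\otimes g$ shows that every $g\in\widehat{\cO}_{Y,y}$ is equal to the image of $\Nm(g)$. Thus $R\cong\widehat{\cO}_{Y,y}$, and $Y$ is a smooth lifting of $Z$.

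For $f$ in a fibrewise dense open set, $V(f)\cap Y$ is finite and \'etale over the base, and $\alpha(f)$ lies on it with all multiplicities equal to one. \'Etale locally, $\alpha(f)$ is then the sum of the sections of $V(f)\cap Y$. Hence $\alpha=[\cO_Y]$. If also $\alpha=[\cO_{Y'}]$ for a flat lifting $Y'$, then $Y'\subseteq Y$ by Lemma~\ref{lem:sheafcarrier}, and so $Y'=Y$.
\end{proof}

\begin{proposition}
If $X$ is smooth over $S$ of pure relative dimension $d+1$, then $D\mapsto[\cO_D]$ is a bijection from the relative effective Cartier divisors on $X_T$ to $\Chow_d(X/S)(T)$.
\end{proposition}
\begin{proof}
We show that $\alpha\mapsto Y_{\Res}$ is an inverse. Let $A$ be a noetherian local ring over $T$ with infinite residue field, and let $p\in X(A)$. Call a tuple $(f_0,\dots,f_d)$ vanishing at $p$ \emph{good} if it generates the ideal of $p$ near $p$, has no other common zero on $Z$, and any $d$ of its entries define a slice. A general tuple vanishing at $p$ is good.

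Suppose that two good tuples differ in only one entry. On the slice defined by the remaining entries, these two forms generate the same ideal near $Z$. So the resultants of the two tuples generate the same ideal of $A$. We can pass from any good tuple to a general one of high degree by changing one entry at a time through good tuples. Hence this ideal is the same for all good tuples. As the residue field is infinite, the values of $\Res_e$ at general tuples vanishing at $p$ generate the ideal of its coefficients on the space of such tuples. Thus the ideal of $Y_{\Res}$ pulls back along $p$ to $(\Res(f_0,\dots,f_d))$ for any good tuple. Taking for $A$ the strict henselizations of the local rings of $X_T$, we see that $D=Y_{\Res}$ is locally principal. Its fibres have dimension $d$, so it is a relative effective Cartier divisor.

Suppose that $\alpha=[\cO_{D'}]$ for a relative effective Cartier divisor $D'$. For a good tuple, the resultant generates the Fitting ideal of the $A$-module $\cO_{D'}/(f_0,\dots,f_d)=p^\ast\cO_{D'}$. This is the pull-back of the ideal of $D'$, so $D=D'$.

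Now let $\alpha$ be arbitrary. For $f=(f_1,\dots,f_d)$ in a fibrewise dense open set, $V(f)$ is a slice and a smooth relative curve. By \cite[6.3]{Del}, a family of zero-cycles on such a curve is given by the determinant on $\cO_\Delta$ for a unique relative effective Cartier divisor $\Delta$. Let $\Delta$ correspond to $\alpha(f)$. For an $A$-point $p$ of $V(f)$, complete $f$ to a good tuple by a general $f_0$ vanishing at $p$. The Fitting ideal argument shows that the ideals of $\Delta$ and $D$ have the same pull-back along $p$. Hence $\Delta=D\cap V(f)$, and $\alpha=[\cO_D]$.
\end{proof}

\end{document}
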